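# The Heisenberg–Euler Lagrangian and Schwinger's formula for slowly varying electromagnetic fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the quantised Dirac field in an external electromagnetic field of arbitrary strength that varies slowly in space and time. For every smooth compactly supported potential, the regularised one-loop action with Feynman's prescription converges to the integral of the complex Heisenberg–Euler Lagrangian. Under a generic condition on classical trajectories we also prove a Szegő-type law for the pair-creation operator. It gives Nikishov's formula for the number of pairs at every mass. Together, the two results give Schwinger's formula for the vacuum persistence probability, with convergence in $L^1_{\rm loc}$ of the mass.

## 1. Introduction

### 1.1 Previous results

Heisenberg and Euler [1] computed the effective Lagrangian of the Dirac vacuum in a constant field. Schwinger [2] identified twice its imaginary part with the decay rate of the vacuum, and Nikishov [3] found the mean number of pairs. In applications these formulas are evaluated on a non-constant field and integrated over space-time [4].

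This step has been justified for static fields in which the Dirac operator keeps a spectral gap:

- Lampart and Lewin [5] treated a scalar field.
- Gravejat, Lewin and Séré [6] treated a purely magnetic field.
- Morellini [7] treated a purely magnetic field at positive temperature.

With a static electric field, the regularised vacuum energy and free energy have been constructed [8, 9]. Rigorous results on pair creation concern an eigenvalue diving into the continuum [10] and bounds in a static model [11]. Landau–Zener transitions of individual semiclassical solutions are analysed in [12, 13].

To my knowledge, none of the three formulas has been derived for general slowly varying fields with an electric component. We do so here. No gap protects the vacuum in this setting, and the number of pairs is proportional to the space-time volume.

### 1.2 Setting

We take $\hbar=c=1$ and absorb the charge in the potential. Fix $A=(\phi,\mathbf A)\in C_c^\infty(\mathbb R^4;\mathbb R^4)$, supported in $\{|X^0|<\tau\}$, with field $F=(E,B)$. As in [6], we use the potential
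$$A_\varepsilon(x)=\varepsilon^{-1}A(\varepsilon x),\qquad x=(t,\mathbf x),$$
whose field is $F(\varepsilon x)$. Put $t_\varepsilon=\tau/\varepsilon$ and
$$D_0=i\partial_t-\phi_\varepsilon,\quad \mathbf D=-i\nabla-\mathbf A_\varepsilon,\quad h_0=\alpha\cdot\mathbf D,\quad h=h_0+m\beta,\quad L=D_0-h .$$
Let $U(t,s)$ be the propagator of $L\psi=0$ on $\mathcal H=L^2(\mathbb R^3;\mathbb C^4)$, and let $S=U(t_\varepsilon,-t_\varepsilon)$. For $\operatorname{Re}m>0$ put $\omega=(h_0^2+m^2)^{1/2}$. Let $P^0_\pm$ be the projections $\frac12(1\pm h/\omega)$ for $A=0$.

**Pair creation.** For $m>0$, the density matrix of the electrons created from the vacuum is
$$\gamma_\varepsilon=P^0_-S^*P^0_+SP^0_- .$$
The mean number of pairs is $\operatorname{Tr}\gamma_\varepsilon$. The vacuum persistence probability is $p_\varepsilon(m)=\det(1-\gamma_\varepsilon)$; see [14, Ch. 10].

**The action.** The in–out projection $\Pi(t)$ is the projection onto $U(t,-t_\varepsilon)\operatorname{Ran}P^0_-$ along $U(t,t_\varepsilon)\operatorname{Ran}P^0_+$, when these spaces are complementary. The Feynman propagator is
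$$G(t,s)=-iU(t,s)(1_{t>s}-\Pi(s)).$$
Schwinger's variational formula for the vacuum amplitude $e^{iW}$ reads $\partial_mW=-\int\operatorname{Tr}\beta(\Pi-P^0_-)\,dt$. Four more derivatives remove the ultraviolet divergences, so we define
$$W^{(5)}_\varepsilon(m)=-\int_{\mathbb R^4}\operatorname{tr}_{\mathbb C^4}\big[\beta\,\partial_m^4(\Pi(t)-P^0_-)\big](\mathbf x,\mathbf x)\,dt\,d\mathbf x. \tag{1}$$
Feynman's prescription is to take $m$ in the quadrant $\mathcal Q=\{\operatorname{Re}m>0,\ \operatorname{Im}m<0\}$.

Let $m_j>0$ and $c_j$ satisfy the Pauli–Villars conditions $\sum_j c_jm_j^k=0$ for $0\le k\le4$. The regularised action is
$$W^{\rm PV}_{\varepsilon,\eta}=\sum_jc_jW_\varepsilon(m_j-i\eta),\qquad \eta>0,$$
where $W_\varepsilon$ is any fivefold primitive of (1). The choice of primitive does not matter.

**The Lagrangian.** Define $a,b\ge0$ by $a^2-b^2=E^2-B^2$ and $ab=|E\cdot B|$. The Heisenberg–Euler Lagrangian is
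$$\mathcal L(F;m)=-\frac1{8\pi^2}\int_0^{e^{i\theta}\infty}e^{-\sigma m^2}\Big(\sigma^2ab\cot(a\sigma)\coth(b\sigma)-1-\frac{\sigma^2}3(b^2-a^2)\Big)\frac{d\sigma}{\sigma^3},$$
where $0<\theta<\pi/2$ and $\operatorname{Re}(e^{i\theta}m^2)>0$. It is holomorphic for $-\pi/2<\arg m<\pi/4$. All expressions are extended to $ab=0$ by continuity. Adding the charge renormalisation term, we put
$$\mathcal L_0=\mathcal L+\frac{b^2-a^2}{24\pi^2}\log m^2 .$$

### 1.3 Results

**Theorem A (Heisenberg–Euler).** Let $A\in C_c^\infty$ be arbitrary and let $\mathcal C\subset\mathcal Q$ be compact. For small $\varepsilon$, the projection $\Pi$ exists and (1) converges for all $m\in\mathcal C$. Uniformly on $\mathcal C$,
$$\varepsilon^4W^{(5)}_\varepsilon(m)\longrightarrow\int_{\mathbb R^4}\partial_m^5\mathcal L_0(F(X);m)\,dX .$$
In particular,
$$\lim_{\eta\downarrow0}\lim_{\varepsilon\to0}\varepsilon^4W^{\rm PV}_{\varepsilon,\eta}=\int_{\mathbb R^4}\sum_jc_j\,\mathcal L_0(F(X);m_j)\,dX .$$

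For real mass, a created particle may later slow down and block the creation of another. We exclude this by a condition on the massless Lorentz equations
$$X'=p,\qquad p'=\mathsf F(X)p,\qquad \mathsf Fp:=(E\cdot\mathbf p,\ p^0E+\mathbf p\times B). \tag{2}$$
The matrix $\mathsf F$ has eigenvalues $\pm a,\pm ib$. So if $a(X)>0$, the equilibrium $(X,0)$ has a stable curve and an unstable curve. They consist of four lightlike branches, two in the future of $X$ and two in its past.

Call $X$ *escaping* if $a(X)>0$ and all four branches leave every compact subset of space-time. Call $A$ *non-trapping* if almost every $X$ with $F(X)\neq0$ is escaping.

**Theorem B (distribution of the pairs).** Let $A$ be non-trapping and $m>0$. For every $f\in C([0,1])$ with $f(p)=O(p)$,
$$\lim_{\varepsilon\to0}\varepsilon^4\operatorname{Tr}f(\gamma_\varepsilon)=\int_{\mathbb R^4}\frac{ab}{4\pi^2}\sum_{n\in\mathbb Z}f\big(e^{-\pi(m^2+2|n|b)/a}\big)\,dX .$$
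In particular, the mean number of pairs satisfies
$$\varepsilon^4\operatorname{Tr}\gamma_\varepsilon\longrightarrow\int_{\mathbb R^4}\frac{ab}{4\pi^2}\coth\Big(\frac{\pi b}a\Big)e^{-\pi m^2/a}\,dX .$$

**Theorem C (Schwinger's formula).** Let $A$ be non-trapping. Then, in $L^1_{\rm loc}((0,\infty),dm)$,
$$-\varepsilon^4\log p_\varepsilon(m)\longrightarrow 2\int\operatorname{Im}\mathcal L\,dX=\int_{\mathbb R^4}\frac{ab}{4\pi^2}\sum_{k\ge1}\frac1k\coth\Big(\frac{k\pi b}a\Big)e^{-k\pi m^2/a}\,dX .$$
For every $m>0$, the lower limit of the left side is at least the right side.

**Theorem D (genericity).** For every compact $\mathsf K\subset\mathbb R^4$, the non-trapping potentials contain a dense $G_\delta$ in the Fréchet space of smooth potentials supported in $\mathsf K$.

None of these results assumes that the field is small. We obtain no rate of convergence, and we do not prove the limit in Theorem C at each individual mass.

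The main step for Theorem A is to show that a Fredholm determinant representing the vacuum amplitude has no zeros in $\mathcal C$ (§4). Convergence at large complex mass (§5) then propagates by Vitali's theorem. Theorem B is proved by a positive commutator and semiclassical propagation (§6). Theorem C follows from A and B by subharmonicity (§7).

## 2. Block diagonalisation

We use the iterated conjugation of Foldy–Wouthuysen and Langmann–Mickelsson [14, 15], in a gauge-covariant form that is uniform in $\varepsilon$.

Let $m$ range over a sector $\mathbb S=\{|m|\ge\kappa,\ |\arg m|\le\frac\pi2-\kappa\}$, with $\kappa>0$ arbitrary. Put
$$\Lambda=(h_0^2+|m|^2)^{1/2},\qquad \|\psi\|_s=\|\Lambda^s\psi\|,\qquad\rho=\langle\varepsilon\mathbf x\rangle .$$
Let $H^s$ be the space with norm $\|\cdot\|_s$. Recall that $h_0^2=\mathbf D^2-\Sigma\cdot B$, where $\Sigma$ is the vector of spin matrices. The commutators $[D_\mu,D_\nu]$ are bounded with all their derivatives. Hence, for $s\in\mathbb N$, $\|\psi\|_s$ is uniformly equivalent to $\sum_{|j|\le s}|m|^{s-|j|}\|\mathbf D^j\psi\|$.

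Let $\delta$ denote any of the derivations $\operatorname{ad}D_\mu$ $(0\le\mu\le3)$ and $\operatorname{ad}\rho$.

- A family $K_\varepsilon(t,m)$, holomorphic in $m$, belongs to $\Psi^k$ if every $\delta_1\cdots\delta_r\partial_m^jK$ maps $H^s$ to $H^{s-k+j}$, uniformly in $\varepsilon,t,m$, for each $s$.
- It belongs to $\Psi^k_c$ if moreover $\rho^wK\in\Psi^k$ for all $w\in\mathbb N$, and $K=0$ for $|t|\ge t_\varepsilon$.

Orders add under products, and $\bigcup\Psi^k_c$ is an ideal. The diamagnetic inequality gives
$$\|\delta_{\mathbf x}\|_{-2}\le C,\qquad \|\Lambda^{-2}\rho^{-2}\|^2_{\mathfrak S_2}\le \frac{C}{\varepsilon^{3}|m|},\qquad \|K\|_{\mathfrak S_1}\le \frac{C}{\varepsilon^{3}|m|}\quad(K\in\Psi_c^{-4}), \tag{3}$$
where $\delta_{\mathbf x}$ is the Dirac mass. In particular, a bounded operator from $H^{-2}$ to $H^2$ has a bounded continuous kernel.

**Lemma 1.** Let $f$ be a product of powers of $\omega$ and $\omega+m$ and a nonnegative integer power of $m$, of total degree $k\in\mathbb Z$. Then $f\in\Psi^k$ and
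$$[D_0,f]\in\Psi_c^{k-1},\qquad[\rho,f]\in\varepsilon\Psi^{k-1},\qquad[K,f]\in\Psi_c^{k+l-1}\quad(K\in\Psi_c^l).$$

*Proof.* The assertions are clear for $\omega^2$. Since $\partial_mf$ is a sum of such products of degree $k-1$, Leibniz's rule reduces us to estimating commutators when $k=-1$.

Write $f=\frac1{2\pi i}\int f(z)r_z\,dz$ with $r_z=(z-h_0^2)^{-1}$, along the rays $-c|m|^2+e^{\pm ic}\mathbb R_+$ with $c$ small. There $|f(z)|\le C|z|^{-1/2}$ and $\|(|z|+\Lambda^2)r_z\|\le C$.

We have $\delta r_z=r_z(\delta h_0^2)r_z$ and $\delta h_0^2\in\Psi^1$. So an iterated commutator of $r_z$ has the form $r_zK_zr_z$, with $K_z$ uniformly of order one. The spectral theorem gives
$$\int|z|^{-1/2}\|\Lambda^{3/2}r_z\psi\|^2\,|dz|\le C\|\psi\|^2 .$$
By Cauchy–Schwarz, the iterated commutators of $f$ have order $-2$.

The same argument applies with a factor $[D_0,h_0^2]\in\Psi^1_c$, $[\rho,h_0^2]\in\varepsilon\Psi^1$ or $[K,h_0^2]\in\Psi_c^{l+1}$. Moving powers of $\rho$ through $r_z$ produces terms of the same form. ∎

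Call an operator *even* if it commutes with $\beta$, and *odd* if it anticommutes with $\beta$.

**Lemma 2.** There is $T\in\Psi^0$ with $T^{-1}\in\Psi^0$ such that
$$\tilde L:=TLT^{-1}=D_0-\beta\omega-\mathcal E-V,$$
where $\mathcal E\in\Psi_c^{-1}$ is even and $V\in\Psi_c^{-20}$ is odd. For real $m$, $T$ is unitary and $\mathcal E,V$ are self-adjoint. With $P=\frac12(1-\beta)$ and $P_{\rm ad}=T^{-1}PT$,
$$P_{\rm ad}-\tfrac12(1-h/\omega)\in\Psi_c^{-2}. \tag{4}$$

*Proof.* Start with $T_0=(\omega+m+\beta h_0)/\sqrt{2\omega(\omega+m)}$. Its inverse is obtained by changing the sign of $h_0$, and $T_0hT_0^{-1}=\beta\omega$. By Lemma 1 we obtain the required form with $V\in\Psi_c^{-1}$.

Suppose $V\in\Psi_c^{-n}$, and put $K=\frac14\beta(\omega^{-1}V+V\omega^{-1})$. Then $K$ and $e^{\pm K}-1$ lie in $\Psi_c^{-n-1}$, and $K^*=-K$ for real $m$. By Lemma 1,
$$[K,\beta\omega]=-\beta(K\omega+\omega K)\equiv-V\pmod{\Psi_c^{-n-1}} .$$
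All other terms produced by conjugating with $e^K$ lie in $\Psi_c^{-n-1}$. Iterate. ∎

**Local limits.** To *recentre* at $X$ means to translate $X/\varepsilon$ to the origin and pass to the radial gauge. The potential then differs from the linear potential of the constant field $F=F(X)$ by $O(\varepsilon\langle x\rangle^2)$, with all derivatives. Our constructions are covariant. They also make sense for a constant field, if we omit $\rho$ and the condition on the time support. We mark constant-field objects by a subscript $F$.

After recentring, $h_0$ converges in the strong resolvent sense, since $C_c^\infty$ is a common core. Say that $\psi_\varepsilon\to\psi$ in $H^s$ if $\Lambda^s\psi_\varepsilon\to\Lambda_F^s\psi$ in $L^2$. The uniform bounds, and dominated convergence in the integrals and series above, show that each operator $K$ of order $k$ that we have constructed then satisfies
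$$K\psi_\varepsilon\to K_F\psi\quad\text{in }H^{s-k}.$$
This applies to $\psi_\varepsilon=\psi=\delta_{\mathbf 0}$ with $s=-2$, because $\delta_{\mathbf 0}$ is a sum of derivatives of order at most two of compactly supported $L^2$ functions. The propagators $U(t,s)$ converge strongly by finite propagation speed. The same statements hold along convergent sequences of constant fields.

## 3. The vacuum determinant

Write $\tilde L=i\partial_t-\tilde H$ and $H_{\rm ad}=\tilde H-V$. Let $\tilde U$ and $U_{\rm ad}$ be the corresponding propagators; $U_{\rm ad}$ is even. By (3) and Duhamel's formula,
$$\Omega(t)=U_{\rm ad}(-t_\varepsilon,t)\tilde U(t,-t_\varepsilon)\in1+\mathfrak S_1 .$$
With $\mathcal H_\pm=\ker(\beta\mp1)$, define
$$\Delta_\varepsilon(m)=\det\nolimits_{\mathcal H_-}\big(P\,\Omega(t_\varepsilon)P\big).$$
This function is holomorphic in $\operatorname{Re}m>0$. It is nonzero exactly when $\Pi$ exists. For real $m$ we have $|\Delta_\varepsilon|^2=p_\varepsilon$, and $P^0_-SP^0_-$ has index zero on $\operatorname{Ran}P^0_-$.

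Let $m\in\mathbb S$ with $\eta=-\operatorname{Im}m\ge0$, and put $Z=\operatorname{Im}(\omega+\beta\mathcal E)$, so that $\operatorname{Im}H_{\rm ad}=\beta Z$. We claim that
$$Z\le-\tfrac12\eta\operatorname{Re}(m)\Lambda^{-1}+Z_+,\qquad Z_+=C\,1_{\{|m|\le C,\ |t|\le t_\varepsilon\}}\,\rho^{-2}\Lambda^{-4}\rho^{-2}. \tag{5}$$
Indeed, $\operatorname{Im}\omega=\operatorname{Im}(m^2)/(2\operatorname{Re}\omega)\le-\eta\operatorname{Re}(m)\Lambda^{-1}$. Since $\mathcal E(m)^*=\mathcal E(\bar m)$ and $\partial_m\mathcal E\in\Psi_c^{-2}$,
$$|\langle\psi,\operatorname{Im}(\beta\mathcal E)\psi\rangle|\le C\eta\,\|\psi\|_{-1/2}\|\rho^{-2}\psi\|_{-3/2}.$$
For large $|m|$ this is absorbed directly. For bounded $m$, interpolate the last norm between the orders $-\frac12$ and $-2$. This proves (5).

**Proposition 3.** For $m\in\mathbb S$ with $\operatorname{Im}m\le0$, we have $\varepsilon^4\log|\Delta_\varepsilon(m)|\le C/|m|$.

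*Proof.* Let $Y(t)=\tilde U(t,-t_\varepsilon)U_{\rm ad}(-t_\varepsilon,t)|_{\mathcal H_-}$. It is a trace-class perturbation of the inclusion $\mathcal H_-\to\mathcal H$. Since $\Delta_\varepsilon=\det PY(t_\varepsilon)$, we have $|\Delta_\varepsilon|^2\le\det (Y^*Y)(t_\varepsilon)$.

Conjugate by the even unitary propagator of $\operatorname{Re}H_{\rm ad}$. Then $\dot Y=(\beta Z-iV)Y-Y\beta Z$, with bounded coefficients. Let $P+Q=Y(Y^*Y)^{-1}Y^*$ be the orthogonal projection onto $\operatorname{Ran}Y$. Then $Q\in\mathfrak S_1$ and
$$\tfrac12\partial_t\log\det Y^*Y=\operatorname{Tr}(\beta ZQ)+\operatorname{Im}\operatorname{Tr}V(P+Q).$$
Because $P+Q$ is a projection, the even part of $\beta Q$ is $Q^2$, and $0\le Q^2\le1$. Hence $\operatorname{Tr}(\beta ZQ)=\operatorname{Tr}(ZQ^2)\le\operatorname{Tr}Z_+$. Now use (3) and integrate over $|t|\le t_\varepsilon$. ∎

**Proposition 4.** If $m\in\mathcal Q$ and $\Delta_\varepsilon(m)\ne0$, then (1) converges absolutely and
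$$W^{(5)}_\varepsilon=-i\,\partial_m^5\log\Delta_\varepsilon+\Theta_\varepsilon. \tag{6}$$
Here $\Theta_\varepsilon$ is holomorphic in $\operatorname{Re}m>0$, real for real $m$, and locally uniformly $O(\varepsilon^{-4})$.

*Proof.* Put $\tilde\Pi=T\Pi T^{-1}$ and
$$N_\varepsilon(m)=\sup_{|t|\le t_\varepsilon}\|\Lambda^6\rho^4(\tilde\Pi(t)-P)\Lambda^6\| .$$
This number is finite. Indeed, for fixed $\varepsilon$ the operators $K$ with $\Lambda^6\rho^4K\Lambda^6$ bounded form an algebra, stable under multiplication by the propagators. It contains $V$, hence $\Omega^{\pm1}-1$, hence $(P\Omega(t_\varepsilon)P)^{-1}-P$. Now $\tilde\Pi(-t_\varepsilon)=(P\Omega(t_\varepsilon)P)^{-1}P\Omega(t_\varepsilon)$, and $\tilde\Pi(t)$ is its conjugate by $U_{\rm ad}(t,-t_\varepsilon)\Omega(t)$.

For $s\ge0$, the operator $\tilde\Pi-P$ at time $\pm(t_\varepsilon+s)$ has a single off-diagonal block. It equals $e^{-is\omega}(\tilde\Pi(\pm t_\varepsilon)-P)e^{-is\omega}$. Since $\operatorname{Im}\omega\le-c\Lambda^{-1}$, we have $\|\Lambda^{-2}e^{-is\omega}\|\le C\langle s\rangle^{-2}$. Thus, locally uniformly in $m$,
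$$\|\tilde\Pi(\pm(t_\varepsilon+s))-P\|_{\mathfrak S_1}\le CN_\varepsilon\,\varepsilon^{-3}\langle s\rangle^{-2}. \tag{7}$$

Differentiate the determinant by Duhamel's formula and use cyclicity of the trace. With a prime for $\partial_m$,
$$i\,\partial_m\log\Delta_\varepsilon=\int_{-t_\varepsilon}^{t_\varepsilon}\operatorname{Tr}(\tilde H'\tilde\Pi-H'_{\rm ad}P)\,dt=\int_{\mathbb R}\operatorname{Tr}\tilde H'(\tilde\Pi-P)\,dt .$$
The second equality holds because odd trace-class operators have trace zero.

Let $J=T'T^{-1}$. Then $\tilde H'=T\beta T^{-1}+[\tilde L,J]$ and $[\tilde L,\tilde\Pi-P]=[V,P]$. Integrating by parts in $t$, with no boundary term by (7), we find
$$i\,\partial_m\log\Delta_\varepsilon=\int\operatorname{Tr}\beta(\Pi-P_{\rm ad})\,dt-\int\operatorname{Tr}J[V,P]\,dt .$$
This gives (6) with
$$\Theta_\varepsilon=-\partial_m^4\int\operatorname{Tr}J[V,P]\,dt-\int\operatorname{tr}\big[\beta\,\partial_m^4(P_{\rm ad}-P^0_-)\big](\mathbf x,\mathbf x)\,dx. \tag{8}$$

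For real $m$, both $J$ and $[V,P]$ are skew-adjoint, so $\Theta_\varepsilon$ is real. The first term of (8) is $O(\varepsilon^{-4})$ by (3).

The last integrand in (8) is bounded by $C\rho^{-4}1_{|t|\le t_\varepsilon}$. By (4), it suffices to check this with $\frac12(1-h/\omega)$ in place of $P_{\rm ad}$. After the spin trace, we must compare the diagonal of $\partial_m^4(m/\omega)=\varphi(h_0)$ with its free value. It is bounded by (3). The function $\varphi$ is a symbol, so $\hat\varphi$ is Schwartz away from $0$. Finite propagation speed for $e^{ish_0}$ therefore shows that the difference decays faster than any power of the distance from $\mathbf x$ to $\operatorname{supp}A_\varepsilon(t,\cdot)$. ∎

## 4. Absence of zeros

We write $L^2H^s$ for the norm $(\int\|\cdot\|_s^2\,dt)^{1/2}$ and the corresponding space.

**Lemma 5.** Let $F$ range over a bounded set of constant fields, and $m$ over a compact subset of $\mathcal Q$. For every $\delta>0$ there is $C_\delta$ such that, for compactly supported $u$,
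$$\|u\|_{L^2H^{-2}}\le\delta\|u\|_{L^2H^{-1/2}}+C_\delta\|L_Fu\|_{L^2H^{-1/2}} .$$

*Proof.* Let $\mathcal X^r$ be the Sobolev scale of $(1+\sum_{\mu=0}^3D_\mu^2)^{1/2}$ on $L^2(\mathbb R^4)$. By interpolation and duality, $L^2H^{-1/2}\subset\mathcal X^{-1/2}$.

Put $\mathsf D=\beta(D_0-h_0)$. Then $\beta L_F=\mathsf D-m$ and
$$\mathsf D^2=\Box+\mathsf S,\qquad\Box=D_0^2-\mathbf D^2,\qquad\mathsf S=\Sigma\cdot B-i\alpha\cdot E .$$
The constant matrix $\mathsf S$ has the four eigenvalues $\pm b\pm ia$.

The operator $\Box$ is a real quadratic Hamiltonian. Conjugation by the unitary group $e^{is\Box}$ acts on $(D_\mu)$ by the matrix $e^{\pm2s\mathsf F}$, whose norm is at most $C\langle s\rangle^3e^{2a|s|}$. By interpolation and duality,
$$\|e^{is\Box}\|_{\mathcal X^r\to\mathcal X^r}\le C_r\big(\langle s\rangle^3e^{2a|s|}\big)^{|r|}. \tag{9}$$
On $\mathcal X^{-1/2}$ the exponential rate is therefore $a$.

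Let $\nu=-\operatorname{Im}m^2>0$ and $f=(\mathsf D-m)u$. For $s>0$,
$$u=e^{is(\mathsf D^2-m^2)}u-i\int_0^se^{is'(\mathsf D^2-m^2)}(\mathsf D+m)f\,ds' . \tag{10}$$
We claim that
$$\|u\|_{\mathcal X^{-5/2}}\le\delta\|u\|_{\mathcal X^{-1/2}}+C_\delta\|f\|_{\mathcal X^{-1/2}}. \tag{11}$$

*Case $a\le\nu/4$.* The exponential in (10) has norm at most $C\langle s\rangle^5e^{(2a-\nu)s}$ on $\mathcal X^{-1/2}$. Taking $s$ large gives (11).

*Case $a>\nu/4$.* A Lorentz transformation from a bounded set brings the field to $E=ae_3$, $B=\pm be_3$. It changes the $\mathcal X^r$ norms by bounded factors, so we may work in this frame.

Split $u=u_++u_-$ according to $\alpha_3=\pm1$. On $\{\alpha_3=-1\}$ we have $\|e^{is\mathsf S}\|=e^{-as}$, which cancels the exponential growth in (9). Hence (10), with $s$ large, gives
$$\|u_-\|_{\mathcal X^{-3/2}}\le\delta\|u\|_{\mathcal X^{-1/2}}+C_\delta\|f\|_{\mathcal X^{-1/2}} .$$
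The $+$ component of the first-order equation reads
$$\big(-\beta\alpha_1D_1-\beta\alpha_2D_2-m\big)u_+=f_+-(\mathsf Du_-)_+ .$$
The operator $\beta\alpha_1D_1+\beta\alpha_2D_2$ is skew-adjoint and has bounded commutators with the $D_\mu$. Since $\operatorname{Re}m>0$, the operator on the left is invertible on every $\mathcal X^r$. This proves (11).

Finally, put $v=\Lambda^{-2}u$. From $D_0u=hu+L_Fu$ we get
$$\|v\|_{\mathcal X^1}\le C\big(\|u\|_{L^2H^{-1/2}}+\|L_Fu\|_{L^2H^{-1/2}}\big).$$
By Lemma 1, $\Lambda^{-2}$ is bounded on $\mathcal X^{-5/2}$. Now use $\|v\|_{\mathcal X^0}\le\delta'\|v\|_{\mathcal X^1}+C_{\delta'}\|v\|_{\mathcal X^{-5/2}}$, followed by (11). ∎

**Proposition 6.** For each compact $\mathcal C\subset\mathcal Q$, the function $\Delta_\varepsilon$ has no zero in $\mathcal C$ when $\varepsilon$ is small.

*Proof.* A zero gives a nonzero solution of $\tilde L\tilde\psi=0$ that lies in $\mathcal H_-$ for $t\le-t_\varepsilon$ and in $\mathcal H_+$ for $t\ge t_\varepsilon$. By (5),
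$$\partial_t\langle\tilde\psi,\beta\tilde\psi\rangle=2\langle\tilde\psi,Z\tilde\psi\rangle+2\operatorname{Im}\langle\tilde\psi,\beta V\tilde\psi\rangle\le-c\|\tilde\psi\|^2_{-1/2}+C1_{|t|\le t_\varepsilon}\|\tilde\psi\|_{-2}^2 . \tag{12}$$
The quantity $\langle\tilde\psi,\beta\tilde\psi\rangle$ is negative in the past and positive in the future. Therefore $\psi=T^{-1}\tilde\psi$ satisfies $L\psi=0$ and
$$0<\|\psi\|_{L^2H^{-1/2}}\le C\|\psi\|_{L^2H^{-2}}<\infty. \tag{13}$$

Take a smooth partition $\sum\chi_j^2=1$ of $\mathbb R^4$ at scale $\varepsilon^{-1/3}$. The maps $\psi\mapsto(\chi_j\psi)_j$ and $(\psi_j)_j\mapsto\sum\chi_j\psi_j$ are uniformly bounded between $L^2H^s$ and $\ell^2(L^2H^s)$ for $s=0,2$. By duality and interpolation they are so for $|s|\le2$. Hence $\sum\|\chi_j\psi\|^2\simeq\|\psi\|^2$ in these norms.

On $\operatorname{supp}\chi_j$, in a radial gauge, the potential differs from that of a constant field $F_j$ by $O(\varepsilon^{1/3})$, with all derivatives. The norms defined by the two potentials are thus equivalent there. Also $\partial\chi_j=O(\varepsilon^{1/3})$. It follows that
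$$\sum_j\|L_{F_j}\chi_j\psi\|^2_{L^2H^{-1/2}}\le C\varepsilon^{2/3}\|\psi\|^2_{L^2H^{-1/2}} .$$
Lemma 5 now gives
$$\|\psi\|_{L^2H^{-2}}\le C(\delta+C_\delta\varepsilon^{1/3})\|\psi\|_{L^2H^{-1/2}} .$$
Choosing first $\delta$ and then $\varepsilon$ small contradicts (13). ∎

## 5. Proof of Theorem A

Let $\mathbb S_\infty=\{|m|>m_*,\ -\frac\pi3<\arg m<-\frac\pi6\}$, with $m_*$ large and independent of $\varepsilon$. There $\operatorname{Im}\omega\le-\frac14|m|^2\Lambda^{-1}$, which dominates any given operator of order $-1$.

### Step 1. Uniform bounds in $\mathbb S_\infty$

The identity in (12) shows that $\langle\tilde\psi,\beta\tilde\psi\rangle$ decreases along solutions. So the block $\tilde U_{--}$ of $\tilde U(t,-t_\varepsilon)$ is injective, hence invertible, and $\|\tilde U_{+-}\tilde U_{--}^{-1}\|\le1$. Since
$$\partial_t\log\det P\Omega(t)P=-i\operatorname{Tr}(V\tilde U_{+-}\tilde U_{--}^{-1}),$$
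we obtain
$$\big|\varepsilon^4\log|\Delta_\varepsilon(m)|\big|\le C/|m|\qquad(m\in\mathbb S_\infty). \tag{14}$$

Let $G_{\rm ad}(t,s)=-iU_{\rm ad}(t,s)(1_{t>s}-P)$, and let $\psi=G_{\rm ad}(f+\delta_s\otimes g)$. Conjugation by $\Lambda^k$, $|k|\le6$, changes $i\partial_t-H_{\rm ad}$ by an even operator of order $-1$. The energy estimate, applied forward in time on $\mathcal H_+$ and backward on $\mathcal H_-$, therefore gives
$$\|\psi\|_{L^\infty H^k}+|m|\,\|\psi\|_{L^2H^{k-1/2}}\le C|m|^{-1}\|f\|_{L^2H^{k+1/2}}+C\|g\|_k. \tag{15}$$
Conjugation by $\rho^4$ adds another even operator of order $-1$ and an even operator of norm $O(\varepsilon)$. By Gronwall's lemma, (15) thus holds with the weight $\rho^4$ on the interval $|t|\le t_\varepsilon$.

Let $\tilde G=TGT^{-1}$. The function $\psi=\tilde G(\cdot,s)g$ satisfies $\psi=G_{\rm ad}(V\psi+\delta_s\otimes g)$. Absorbing $V\psi$ in (15) yields
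$$\|\tilde G(\cdot,s)g\|_{L^\infty H^k\cap L^2H^{k-1/2}}\le C\|g\|_k. \tag{16}$$
Moreover $i(\tilde\Pi(s)-P)g=(G_{\rm ad}V\psi)(s)$. Use (16) with $k=-6$, then $V\in\Psi_c^{-20}$, then the weighted form of (15) with $k=6$. We conclude that $N_\varepsilon(m)\le C$ on $\mathbb S_\infty$.

By (7) and Cauchy's estimates, the times $|t|>t_\varepsilon$ contribute $O(\varepsilon^{-3})$ to (1). For $|t|\le t_\varepsilon$ the integrand is bounded by $C\rho^{-4}$, by the bound on $N_\varepsilon$ and the proof of Proposition 4. By dominated convergence, it remains to compute its limit at $x=X/\varepsilon$.

### Step 2. The local limit

Recentre at $X$ and let $\psi_\varepsilon=G(\cdot,0)\delta_{\mathbf 0}\beta$, a matrix of distributions. It satisfies
$$(\mathsf D-m)\psi_\varepsilon=\delta^{(4)},\qquad\psi_\varepsilon(0^-,\mathbf z)=i\,\Pi(0)(\mathbf z,\mathbf 0)\beta .$$
By (16) with $k=-2$, it has distributional limit points. They lie in $\mathcal X^{-3}$ and solve the same equation for the constant field $F(X)$.

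For $m_*$ large, (9) shows that $e^{is(\mathsf D^2-m^2)}$ decays exponentially on $\mathcal X^{-4}$. So (10) determines the limit:
$$\psi=-i\int_0^\infty e^{is(\mathsf D^2-m^2)}(\mathsf D+m)\delta^{(4)}\,ds .$$
This distribution depends continuously on $F$.

Suppose first that $ab\ne0$. In Lorentz coordinates where $E$ and $B$ are parallel to $e_3$, put $\zeta_\parallel=z_3^2-z_0^2$ and $\zeta_\perp=z_1^2+z_2^2$. The Mehler–Schwinger formula [2] states that, for $\sigma=is$ and $bs\notin\pi\mathbb Z$,
$$e^{is\Box}\delta^{(4)}=\frac{i}{16\pi^2}\frac{ab\;e^{-\Phi}}{\sin(a\sigma)\sinh(b\sigma)},\qquad4\Phi=a\cot(a\sigma)\zeta_\parallel+b\coth(b\sigma)\zeta_\perp .$$
We have $\operatorname{tr}e^{\sigma\mathsf S}=4\cos(a\sigma)\cosh(b\sigma)$. The term containing $\mathsf D\delta^{(4)}$ has trace zero, because it contains an odd number of Dirac $\gamma$-matrices. Hence
$$\partial_m^4\operatorname{tr}\psi(z)=-\frac i{4\pi^2}\int ab\cot(a\sigma)\coth(b\sigma)\,\partial_m^4\big(me^{-\sigma m^2}\big)\,e^{-\Phi}\,d\sigma, \tag{17}$$
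where the integral runs along $i\mathbb R_+$ in the sense of distributions.

In the strip $0<\operatorname{Re}\sigma<\pi/(2a)$,
$$\operatorname{Re}\big(b\coth b\sigma\big)\ge\operatorname{Re}\sigma^{-1}\ge\operatorname{Re}\big(a\cot a\sigma\big)\ge0 .$$
The first inequality follows from partial fractions and the second from the maximum principle. So $|e^{-\Phi}|\le1$ when $z$ is spacelike.

For spacelike $z$ we may therefore move the contour to the path from $0$ to $\sigma_0(1+i)$ and then to $\sigma_0+i\infty$, with $\sigma_0>0$ small. The origin contributes nothing, since $\partial_m^4(me^{-\sigma m^2})=O(\sigma^2)$. The integrals over small semicircles around the poles $i\pi n/b$ are bounded and tend to zero when $\zeta_\perp>0$, so they contribute nothing either.

On the new contour, (17) is continuous in $F$ and in spacelike $z$, because $4\Phi=-z\cdot\mathsf F\cot(\sigma\mathsf F)z$ in the Minkowski product. It therefore holds for $ab=0$ as well.

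The equation and (16) make $\psi_\varepsilon$ equicontinuous in $t<0$, with values in $H^{-3}_{\rm loc}$. So $\psi_\varepsilon(0^-)\to\psi(0^-)$ as distributions, and by holomorphy the $m$-derivatives converge too. Moreover $\partial_m^4\Pi(0)\delta_{\mathbf 0}$ is bounded in $H^2$, hence locally equicontinuous. We may thus let $z=(0,\mathbf z)\to0$ in (17), and obtain
$$-\operatorname{tr}\big[\beta\,\partial_m^4\Pi(0)\big](\mathbf 0,\mathbf 0)\longrightarrow-\frac1{8\pi^2}\int ab\cot(a\sigma)\coth(b\sigma)\,\partial_m^5e^{-\sigma m^2}\,\frac{d\sigma}\sigma .$$
Subtracting the value at $F=0$ and rotating the contour gives $\partial_m^5\mathcal L_0(F(X);m)$. This proves the convergence in $\mathbb S_\infty$.

### Step 3. Analytic continuation

Let $u_\varepsilon=\varepsilon^4\log|\Delta_\varepsilon|$, and let $O\Subset\mathcal Q$ be a connected open set meeting $\mathbb S_\infty$. For small $\varepsilon$, the function $u_\varepsilon$ is harmonic on $O$ by Proposition 6. It is bounded above by Proposition 3, and bounded below at one point by (14).

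By Harnack's inequality, $u_\varepsilon$ is locally bounded in $O$, uniformly in $\varepsilon$. The same then holds for $\varepsilon^4\partial_m^5\log\Delta_\varepsilon$ and, by (6), for $\varepsilon^4W^{(5)}_\varepsilon$. Vitali's theorem completes the proof of Theorem A. ∎

## 6. Proof of Theorem B

Now $m>0$ is fixed. Write $\mathrm d_HK=\partial_tK+i[\phi_\varepsilon+h,K]$ for the Heisenberg derivative. Put
$$R=\mathrm d_HP_{\rm ad}=iT^{-1}[V,P]T\in\Psi_c^{-20},\qquad P^{\rm out/in}(t)=U(t,\pm t_\varepsilon)P^0_-U(\pm t_\varepsilon,t).$$
Then
$$Q(t):=P^{\rm out}(t)-P^{\rm in}(t)=\int U(t,s)R(s)U(s,t)\,ds .$$

Let $S_{--}=P^0_-SP^0_-$. The two diagonal blocks of $Q^2$ have the same nonzero eigenvalues as $1-S_{--}^*S_{--}=\gamma_\varepsilon$ and $1-S_{--}S_{--}^*$, respectively. These coincide because $S_{--}$ has index zero. So, with the continuous function $g(x)=f(x^2)/x$,
$$2\operatorname{Tr}f(\gamma_\varepsilon)=\int\operatorname{Tr}\big(g(Q(t))R(t)\big)\,dt=\int_{\mathbb R^4}\operatorname{tr}\big\langle\Lambda^{-2}\delta_{\mathbf x},\,g(Q(t))R(t)\Lambda^2\delta_{\mathbf x}\big\rangle\,dx. \tag{18}$$
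The last integrand is bounded by $C\rho^{-4}1_{|t|\le t_\varepsilon}$. At $x=X/\varepsilon$ it tends to zero if $F(X)=0$, since then $R_F=0$. It remains to find its limit at an escaping point.

### 6.1 Local convergence of the in and out projections

**Lemma 7.** For a constant field with $a>0$, the strong limits
$$P_F^{\rm out/in}=\lim_{t\to\pm\infty}U_F(0,t)P_{{\rm ad},F}(t)U_F(t,0)$$
exist and are strongly continuous in $F$. If $X$ is escaping, then after recentring at $X$ we have $P^{\rm out/in}(0)\to P^{\rm out/in}_{F(X)}$ strongly.

*Proof.* We treat $P^{\rm out}$; the other case is symmetric. Weak convergence of orthogonal projections to an orthogonal projection implies strong convergence. So fix a normalised $\psi\in C_c^\infty$ and study
$$n_\varepsilon(t)=\langle P_{\rm ad}(t)\rangle_t,$$
where $\langle\cdot\rangle_t$ is the expectation in the state $\psi_\varepsilon(t)=U(t,0)\psi$. Note that $n_\varepsilon(2t_\varepsilon)=\langle\psi,P^{\rm out}(0)\psi\rangle$.

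*Step 1: a positive commutator.* Since $a>0$, there is a unit vector $e$ with $e\cdot E>|B\times e|$ at $X$. Take $e=\pm B/|B|$ if $E\cdot B\ne0$, and $e=E/|E|$ otherwise. For $\xi=e\cdot\mathbf D$,
$$M:=\mathrm d_H\xi=e\cdot E+\alpha\cdot(B\times e).$$
By finite propagation speed, there are $c,\delta_0>0$ such that $M\ge2c$ on $\operatorname{supp}\psi_\varepsilon(t)$ for $0\le t\le\delta_0/\varepsilon$. Extend $M$ from this region to a matrix function $\tilde M\ge2c$ with Lipschitz constant $O(\varepsilon)$.

The operator $e^{ir\xi}$ is a translation by $re$ times a phase. Hence
$$\mathrm d_He^{ir\xi}=irMe^{ir\xi}+O(\varepsilon r^2),\qquad[e^{ir\xi},\tilde M]=O(\varepsilon|r|).$$
Let $\varphi(\xi)=\arctan((\xi-\xi_0)/\lambda)$ with $\lambda\ge1$. Fourier inversion gives
$$\langle\mathrm d_H\varphi(\xi)\rangle_t=\big\langle\sqrt{\varphi'}\,\tilde M\sqrt{\varphi'}\big\rangle_t+O(\varepsilon\lambda^{-2})\ge2c\,\langle\varphi'(\xi)\rangle_t-C\varepsilon\lambda^{-2}. \tag{19}$$

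Apply (19) with the moving centre $\xi_0=2ct-\lambda^2$. Then $\langle\frac\pi2-\varphi\rangle_t$ is $O(\lambda^{-1})$ at $t=0$, and its derivative is at most $C\varepsilon\lambda^{-2}$. Choosing $\lambda^2=ct$ at the final time gives
$$\|1(\xi\le ct)\psi_\varepsilon(t)\|^2\le Ct^{-1/2},\qquad 1\le t\le\delta_0/\varepsilon. \tag{20}$$

Next apply (19) with $\xi_0=0$ and $\lambda=1$. Since $\pm R\le C\Lambda^{-2}\le C(1+\xi^2)^{-1}$, it gives, together with (20),
$$|n_\varepsilon(t_2)-n_\varepsilon(t_1)|\le Ct_1^{-1/2}+C\varepsilon t_2,\qquad1\le t_1\le t_2\le\delta_0/\varepsilon. \tag{21}$$

For a constant field these estimates hold with $\varepsilon=0$. In particular, (19) gives
$$\int\|(1+\xi^2)^{-1/2}U_F(t,0)\psi\|^2dt\le C\|\psi\|^2 .$$
By Cauchy–Schwarz, $\int U_F(0,t)R_F(t)U_F(t,0)\,dt$ converges strongly, so $P_F^{\rm out}$ exists. Estimate (21) is locally uniform in $F$, which proves continuity in $F$.

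For fixed $t_1$, $n_\varepsilon(t_1)$ converges to its constant-field value. By (21), it now suffices to show that
$$n_\varepsilon(2t_\varepsilon)-n_\varepsilon(\delta/\varepsilon)\to0\qquad\text{for each }\delta>0. \tag{22}$$

*Step 2: semiclassical propagation.* In the variables $(\mathsf t,\mathbf y)=\varepsilon(t,\mathbf x)$, the Dirac equation is semiclassical with parameter $\varepsilon^2$. Its symbol is $\mathsf h=\phi+\alpha\cdot\mathbf p+\varepsilon m\beta$, where $\mathbf p$ is the symbol of $\varepsilon\mathbf D$. On $\{\mathbf p\ne0\}$, the eigenvalues $\lambda_\pm$ and eigenprojections $\mathsf P_\pm$ of $\mathsf h$ are smooth, uniformly in $\varepsilon$.

We recall the transport argument for Wigner measures [16]. Let $q\in C_c^\infty(\{\mathbf p\neq0\})$. The block-diagonal part of
$$\partial_{\mathsf t}(q\mathsf P_\pm)+\tfrac12\{\mathsf h,q\mathsf P_\pm\}-\tfrac12\{q\mathsf P_\pm,\mathsf h\}$$
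is $(\partial_{\mathsf t}q+\{\lambda_\pm,q\})\mathsf P_\pm$. The off-diagonal part equals $-i[\mathsf h,q_1]$ for a smooth compactly supported $q_1$. So the Weyl quantisation of $q\mathsf P_\pm+\varepsilon^2q_1$ has Heisenberg derivative, in $\mathsf t$, equal to the quantisation of that diagonal part, up to $O(\varepsilon^2)$.

Hence, along a subsequence, the Wigner measures $\nu_\pm(\mathsf t)$ of the two modes exist on $\{\mathbf p\ne0\}$ for all $\mathsf t$. They are transported there by
$$\dot{\mathbf y}=\pm\mathbf p/|\mathbf p|,\qquad\dot{\mathbf p}=E+\dot{\mathbf y}\times B. \tag{23}$$
This is (2) with $p^0=\pm|\mathbf p|$, parametrised by time.

Since $\mathrm d_H\mathbf D$ is bounded, $\|\mathbf D\psi_\varepsilon(t)\|\le C(1+t)$. Together with (20), this shows that for $0<\mathsf t\le\delta_0$, the measure $\nu_++\nu_-$ is a probability measure on
$$\{|\mathbf y|\le\mathsf t,\ e\cdot\mathbf p\ge c\mathsf t\},\qquad\text{with}\quad\int|\mathbf p|^2\,d(\nu_++\nu_-)\le C\mathsf t^2 .$$
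Thus almost every trajectory extends backward to $\mathsf t=0$, tends to $(\mathbf 0,\mathbf 0)$, and satisfies $c\mathsf t\le|\mathbf p|\le C\mathsf t$. In the parameter of (2) it converges exponentially to $(X,0)$. By the stable manifold theorem, it is one of the two future branches of $X$.

Because $X$ is escaping, these branches never reach $\mathbf p=0$. They therefore carry constant masses $w_\pm$, with $w_++w_-=1$, for all $\mathsf t>0$. By (4) and the semiclassical functional calculus for $\varepsilon h$, we get $n_\varepsilon(\mathsf t/\varepsilon)\to w_-$ for every $\mathsf t>0$. Every subsequence has a further subsequence with this property, which proves (22). ∎

### 6.2 The constant-field density

Let $X$ be escaping, $F=F(X)$ and $Q_F=P_F^{\rm out}-P_F^{\rm in}$. By Lemma 7, the integrand of (18) at $X/\varepsilon$ tends to $\operatorname{Tr}(g(Q_F)\varrho_F)$, where
$$\varrho_F=\sum_{j=1}^4\big|R_F\Lambda_F^2\delta_{\mathbf 0}v_j\big\rangle\big\langle\Lambda_F^{-2}\delta_{\mathbf 0}v_j\big|$$
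and $(v_j)$ is an orthonormal basis of $\mathbb C^4$.

Identify $\mathcal H$ with the space of solutions of $L_F\psi=0$. The magnetic space-time translations $\mathcal T_x$ act unitarily on it. Integrating first in space and then in time gives, in the weak sense,
$$\int_{\mathbb R^4}\mathcal T_x\varrho_F\mathcal T_x^*\,dx=\int U_F(0,t)R_F(t)U_F(t,0)\,dt=Q_F. \tag{24}$$

Suppose that $b>0$. Then $\mathcal T_x$ is a Weyl system for the symplectic form $F$, whose Pfaffian is $\pm ab$. By the Stone–von Neumann theorem, $\mathcal H=\mathcal H_0\otimes\mathfrak h$, with $\mathcal T$ acting irreducibly on $\mathcal H_0$. By Moyal's orthogonality relation [17, Ch. 1], the left side of (24) equals $\frac{4\pi^2}{ab}\,1\otimes\operatorname{Tr}_{\mathcal H_0}\varrho_F$. Hence $Q_F=1\otimes\mathsf q$, and
$$\operatorname{Tr}\big(g(Q_F)\varrho_F\big)=\frac{ab}{4\pi^2}\operatorname{Tr}_{\mathfrak h}f(\mathsf q^2). \tag{25}$$

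The right side can be computed in any Lorentz frame. Indeed, the projections $P^{\rm out/in}$ on the solution space and the escaping property are invariant under proper orthochronous transformations. The unitary map between Cauchy data on two spacelike hyperplanes through the origin converges strongly as $\varepsilon\to0$, by finite propagation speed. Lemma 7, applied in both frames, shows that $Q_F$ does not depend on the frame.

So take $E=ae_3$, $B=\pm be_3$, and a gauge with $\phi=0$ and $D_3=p_3+at$. The operator $h_\perp=\alpha_1D_1+\alpha_2D_2+m\beta$ anticommutes with $\alpha_3$. Its square commutes with the dynamics and with $\mathcal T$. The eigenvalues of $h_\perp^2$ are the Landau levels $\mu_n^2=m^2+2nb$, $n\ge0$, with eigenspaces
$$L^2(dp_3)\otimes L^2(\text{guiding centre})\otimes\mathbb C^{2d_n},\qquad d_0=1,\quad d_n=2\ \ (n\ge1).$$
The two commuting generators of $\mathcal T$ displayed here have simple joint spectrum on $\mathcal H_0$. So the $n$-th level has dimension $2d_n$ in $\mathfrak h$.

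On this level the Hamiltonian is a direct sum of copies of $(p_3+at)\sigma_3+\mu_n\sigma_1$, where $\sigma_j$ are the Pauli matrices. By (4), $P_F^{\rm out/in}$ select the lower instantaneous eigenvector at $t=\pm\infty$. The Landau–Zener formula [18] says that the probability of passing from the lower to the upper eigenvector is $e^{-\pi\mu_n^2/a}$. This number is therefore the value of $Q_F^2$ on the $n$-th level, and (25) equals
$$2\,\frac{ab}{4\pi^2}\sum_{n\in\mathbb Z}f\big(e^{-\pi(m^2+2|n|b)/a}\big).$$

Now suppose that $b=0$. Being escaping is an open condition on $(A,X)$, by continuous dependence of the stable and unstable curves. So we can perturb $A$ slightly to make $b(X)>0$ while $X$ remains escaping. The left side of (25) is continuous in $F$ by Lemma 7, so the formula extends to $b=0$.

Dominated convergence in (18) proves Theorem B. ∎

## 7. Proof of Theorem C

Put $\mathcal W(m)=\int\mathcal L(F(X);m)\,dX$. The series for $2\operatorname{Im}\mathcal W$ in the statement is obtained from the residues at $\sigma=k\pi/a$.

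For real $m$ we have $2u_\varepsilon=\varepsilon^4\log p_\varepsilon\le0$. Apply Theorem B to $f(p)=\min\{k,-\log(1-p)\}$ and let $k\to\infty$. Expanding the logarithm and summing over $n$ gives the same series. Thus
$$\limsup_{\varepsilon\to0}u_\varepsilon(m)\le-\operatorname{Im}\mathcal W(m)\qquad\text{for every }m>0. \tag{26}$$
This is the pointwise assertion of the theorem.

Take any sequence $\varepsilon\to0$. By §5 and Proposition 4, along a subsequence $u_\varepsilon$ converges locally uniformly in $\mathcal Q$ to a harmonic function $u$, and $\varepsilon^4\Theta_\varepsilon$ converges in $\operatorname{Re}m>0$. By (6) and Theorem A,
$$u=\operatorname{Re}(i\mathcal W+i\vartheta+q),$$
where $\vartheta$ is holomorphic in $\operatorname{Re}m>0$ and real on the real axis, and $q$ is a real polynomial. So $u$ extends continuously to $(0,\infty)$, where it equals $-\operatorname{Im}\mathcal W+q$.

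*The polynomial $q$ vanishes.* For large $r$, consider the half-disc
$$\{|m-r|<\tfrac9{10}r,\ \operatorname{Im}m<0\},$$
which contains $re^{-i\pi/4}$. On it $u\le C/r$ by Proposition 3, while $u(re^{-i\pi/4})\ge-C/r$ by (14). The Poisson representation of the nonnegative function $C/r-u$ gives
$$\frac1r\int_{r/2}^{3r/2}|u(m)|\,dm\le\frac Cr .$$
Since $\operatorname{Im}\mathcal W(m)\to0$ as $m\to+\infty$, this forces $q=0$.

*The lower bound.* Let $I\Subset(0,\infty)$ be an interval and let $O$ be the lower half-disc with diameter $I$. Let $\varpi$ be the harmonic measure of $O$ at a point $m_1\in O$. The function $u_\varepsilon$ is subharmonic near $\overline O$, so
$$\int_{\partial O}u\,d\varpi=u(m_1)=\lim u_\varepsilon(m_1)\le\liminf\int_{\partial O}u_\varepsilon\,d\varpi .$$
On the open arc, $u_\varepsilon\to u$ and $u_\varepsilon\le C$. Fatou's lemma therefore gives
$$\liminf\int_I(u_\varepsilon-u)\,d\varpi\ge0 .$$
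On the other hand, $(u_\varepsilon-u)_+\to0$ boundedly on $I$, by (26). Hence $u_\varepsilon\to u$ in $L^1(I,\varpi)$.

The density of $\varpi$ is continuous and positive in the interior of $I$. Since $I$ and the sequence were arbitrary, Theorem C follows. ∎

## 8. Proof of Theorem D

Consider a condition on $(A,X)$ that is open, and a bounded open set $O\subset\mathbb R^4$. The measure of the set of $X\in O$ satisfying the condition is lower semicontinuous in $A$. So the potentials for which almost every $X\in O$ satisfies it form a $G_\delta$. By the theorems of Lindelöf and Baire, it suffices to prove two local density statements in the interior of $\mathsf K$.

*First statement: $E\cdot B\neq0$ almost everywhere in a given ball $O\Subset\operatorname{int}\mathsf K$.* Let $A'$ be supported in $\mathsf K$ and have a constant field in $O$, with $E'\cdot B'\ne0$. For $A+vA'$, the quantity $E\cdot B$ at each $X\in O$ is a nonzero polynomial in $v\in\mathbb R$. By Fubini's theorem, almost every $v$ has the required property.

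*Second statement: near any $(A_0,X_0)$ with $a(X_0)>0$, a given branch escapes for almost every $X$, for a dense set of $A$.* We treat a future branch; past branches are symmetric. A branch fails to escape only if it reaches $\mathbf p=0$ in finite time.

Fix a time $\mathsf t_1$ slightly larger than $X_0^0$. Let $\mathcal B_A$ be the set of data $(\mathbf y,\mathbf p)$, $\mathbf p\ne0$, at time $\mathsf t_1$ whose trajectory under (23) later reaches $\mathbf p=0$.

This set is null. Indeed, the flow preserves Lebesgue measure and $|\dot{\mathbf p}|\le C$. A trajectory going from $|\mathbf p|>\delta$ to $\mathbf p=0$ therefore spends a time at least $\delta/C$ in $\{0<|\mathbf p|<\delta\}$ above $\mathsf K$. That region has volume $O(\delta^3)$ in $(\mathsf t,\mathbf y,\mathbf p)$. So the data in $\mathcal B_A$ with $|\mathbf p|>\delta$ have measure $O(\delta^2)$, and we let $\delta\to0$.

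Let $\Gamma_A(X)=(\mathbf y,\mathbf p)$ be the point of the branch of $X=(X^0,\mathbf X)$ at time $\mathsf t_1$. It is smooth in $X$, by the stable manifold theorem with parameters. Since the branch starts at $X$, the derivative $\partial_{\mathbf X}\mathbf y$ is invertible when $\mathsf t_1$ is close to $X_0^0$.

For $v\in\mathbb R^3$, let $A_v$ be obtained by adding $-\theta(\mathsf t)\chi(\mathbf y)\,v\cdot\mathbf y$ to the scalar potential. Here $\chi$ is a cutoff equal to one near the branch at time $\mathsf t_1$, and $\theta\ge0$ is a smooth bump of integral one supported just before $\mathsf t_1$. We choose them so that the perturbation is supported in $\mathsf K$. Then $\mathcal B_{A_v}=\mathcal B_A$.

As $\theta$ concentrates, $\partial_v(\mathbf y,\mathbf p)$ at $v=0$ tends to $(0,\mathrm{Id})$. For a suitable fixed $\theta$, the map $(X,v)\mapsto\Gamma_{A_v}(X)$ is therefore a submersion near $(X_0,0)$, uniformly for $A$ near $A_0$. The preimage of the null set $\mathcal B_A$ is null. By Fubini's theorem, for almost every small $v$ the branch escapes for almost every $X$ near $X_0$. ∎
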